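\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{qn}[theorem]{Question}

\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bH}{\mathbf H}
\newcommand{\bs}{\backslash}
\newcommand{\ep}{\epsilon}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Comm}{\operatorname{Comm}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Commensurators and property A]{Commensurators, coset graphs, and property A}
\author{Claude}
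\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a Zariski dense subgroup of an arithmetic lattice $\La$ in a simple Lie group. We prove that the commensurator of $\G$ is discrete if $\G$ lies in an infinite index normal subgroup of $\La$ with exact quotient, or in a subgroup which is not co-amenable and whose coset graph has property A. This answers the Greenberg--Shalom question for such groups with no assumption on the generators, normalizer, limit set or growth of $\G$. In particular, the coset graph of a counterexample in $\PSL_n(\Z)$, $n\geq3$, cannot have property A. We also prove a related arithmeticity criterion for discrete groups which are not assumed to lie in a lattice.
\end{abstract}

\maketitle

\section{Introduction}

Margulis \cite{margulis} proved that an irreducible lattice in a semisimple Lie group is arithmetic exactly when its commensurator is dense. Greenberg \cite{greenberg}, for hyperbolic isometries, and Shalom, in general, asked whether a dense commensurator already forces finite covolume.

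Throughout, $G$ is a connected, non-compact, simple Lie group with trivial center, and $\Comm(\G)$ is the commensurator in $G$ of a subgroup $\G$. If $\G$ is Zariski dense then the Lie algebra of the closure of $\Comm(\G)$ is an ideal, so $\Comm(\G)$ is discrete or dense. The question therefore takes the following form.

\begin{qn}[see \cite{llr,fmvl}]\label{q:main}
Let $\G<G$ be discrete, Zariski dense and of infinite covolume. Must $\Comm(\G)$ be discrete?
\end{qn}

The answer is known to be positive in these cases:
\begin{enumerate}
\item The limit set of $\G$ is not the whole Furstenberg boundary \cite{greenberg,mj}.
\item $\G$ is finitely generated and $G$ is $\PSL_2(\R)$ or $\PSL_2(\C)$ \cite{greenberg,llr,mj}.
\item $\G$ is normal in a lattice. Koberda and Mj treated terms of the lower central and derived series of certain subgroups of $\PSL_2(\Z)$ \cite{km1}, and then normal subgroups of arithmetic lattices whose quotient surjects onto $\Z$ \cite{km2}. Fisher, Mj and van Limbeek \cite{fmvl} settled the general case.
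\end{enumerate}

A positive answer in general would have many consequences \cite{bfmvl}. The groups which arise in those applications are the integral parts of groups of rational matrices. As is pointed out in \cite{fmvl}, they are not expected to be finitely generated or normal. In this paper we replace such assumptions by conditions on the large scale geometry of a coset space.

\subsection{The main results}

If $N$ is a subgroup of a finitely generated group $\La$, we regard $N\bs\La$ as a graph, the \emph{coset graph}, by joining $N\lambda$ to $N\lambda t$ for each generator $t$. Yu's \emph{property A} \cite{yu}, recalled in Section~\ref{sec:A}, is a weak form of amenability for metric spaces. It holds for all bounded degree graphs of finite asymptotic dimension. A finitely generated group is \emph{exact} if its Cayley graph has property A. Amenable groups, hyperbolic groups and linear groups are exact \cite{ny,ghw}. The first groups known not to be exact were Gromov's random groups containing expanders \cite{gromov}.

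\begin{theorem}\label{thm:quotient}
Let $\La<G$ be an arithmetic lattice and let $\G<\La$ be Zariski dense. Let $\phi\colon\La'\to Q$ be a surjection from a finite index subgroup of $\La$ onto an exact group. Suppose that $\phi(\G\cap\La')$ is amenable and has infinite index in $Q$. Then
\[[\Comm(\G):\Comm(\G)\cap\La]<\infty.\]
In particular, $\Comm(\G)$ is discrete.
\end{theorem}

When $Q$ is infinite, the theorem applies to \emph{every} Zariski dense subgroup of $\ker\phi$. Read in the other direction, it says that a Zariski dense subgroup of $\La$ with dense commensurator virtually surjects onto every amenable quotient of every finite index subgroup of $\La$. In the setting of \cite{km1} we obtain:

\begin{cor}\label{cor:modular}
Let $H<\PSL_2(\Z)$ be a finite index subgroup with $b_1(H)\geq1$. Every non-elementary subgroup of $[H,H]$ has discrete commensurator in $\PSL_2(\R)$.
\end{cor}

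Theorem~\ref{thm:quotient} and the theorem of \cite{fmvl} do not imply one another. The latter allows arbitrary lattices and quotients, but concerns only the kernel itself.

Our second result involves no normal subgroups. A discrete subgroup $N<G$ is \emph{co-amenable} if $G$ has almost invariant vectors in $L^2(N\bs G)$. For isometries of real hyperbolic $n$--space, this means that the critical exponent of $N$ takes its maximal value $n-1$.

\begin{theorem}\label{thm:coset}
Let $\La<G$ be an arithmetic lattice, and let $\G\leq N\leq\La$, where $\G$ is Zariski dense and $N\bs\La$ has property A. Suppose that $\Comm(\G)\cap\La$ has infinite index in $\Comm(\G)$, as is the case if $\Comm(\G)$ is not discrete. Then:
\begin{enumerate}
\item $N$ is co-amenable in $G$;
\item if $N=\G$, then $\G$ is commensurated by a finite index subgroup of $\La$.
\end{enumerate}
\end{theorem}

If $G$ has Kazhdan's property (T) then co-amenable discrete subgroups are lattices. Since arithmetic lattices have dense commensurators and finite graphs have property A, we get the following criterion.

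\begin{cor}\label{cor:T}
Suppose that $G$ is not locally isomorphic to $\mathrm{SO}(n,1)$ or $\mathrm{SU}(n,1)$, and let $\La<G$ be an arithmetic lattice. A Zariski dense subgroup $\G<\La$ has finite index if and only if $\Comm(\G)$ is dense and $\G\bs\La$ has property A.
\end{cor}

Finally, the ambient lattice can be traded for a condition on short loops. Give $\G\bs G$ the metric induced by a left invariant Riemannian metric on $G$. For a compact set $B\subset G$, put
\[W_B=\{y\in\G\bs G\mid \Stab_G(y)\cap B\textrm{ generates a non-amenable group}\}.\]

\begin{theorem}\label{thm:general}
Let $\G<G$ be a discrete Zariski dense subgroup with dense commensurator. Suppose that $\G\bs G$ has property A and that every $W_B$ has finite volume. Then $\G$ is an arithmetic lattice.
\end{theorem}

The condition on $W_B$ holds, for instance, if the injectivity radius tends to infinity outside compact sets.

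The proofs in \cite{km1,km2,fmvl} use the action of a lattice on its normal subgroup. We use instead the dynamics of a finitely generated Zariski dense subgroup $\G_0<\G$, in the following steps.
\begin{enumerate}
\item A large commensurator provides infinitely many finite $\G_0$--orbits in $\La\bs G$ which lift to finite orbits in $N\bs G$. The orbits downstairs equidistribute, by Benoist--Quint \cite{bq}, and are expanders, by He--de Saxc\'e \cite{hs} (Section~\ref{sec:orbits}).
\item Property A cuts a lifted orbit into almost invariant pieces of bounded diameter. Expansion forces one piece to cover nearly the whole orbit downstairs (Section~\ref{sec:local}).
\item Equidistribution turns limits of these pieces into square integrable functions, to which the representation theory of $G$ applies (Section~\ref{sec:limits}).
\item For Theorem~\ref{thm:general}, we cut up an average of Hecke orbits, which escapes to infinity by the mean ergodic theorem (Section~\ref{sec:general}).
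\end{enumerate}

The use of expanders as an obstruction in coarse geometry is due to Gromov \cite{gromov}. The cutting procedure is a form of the proof that property A implies uniform local amenability \cite{bnsww}. Section~\ref{sec:general} adapts Willett's observation \cite{willett} that graphs of large girth obstruct property A.

\subsection*{A conjectural picture}

We do not settle Question~\ref{q:main}, even for subgroups of $\PSL_2(\Z)$. Our method shows that the commensurator lies virtually in $\La$, and this stronger conclusion is false in general (Section~\ref{sec:example}). We also do not exclude the co-amenable case of Theorem~\ref{thm:coset}. When $N=\G$, part (2) places that case within the scope of the Margulis--Zimmer conjecture on commensurated subgroups of $S$--arithmetic lattices (see \cite{fmvl}). Theorem~\ref{thm:quotient} suggests the following intermediate statement.

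\begin{conj}
A Zariski dense subgroup of an arithmetic lattice $\La<G$ whose commensurator is dense has open closure in the profinite completion of $\La$.
\end{conj}

\subsection{Preliminaries on property A}\label{sec:A}

We write $\|\cdot\|$ for the total variation norm of a measure. A family of metric spaces has \emph{property A uniformly} if for all $r,\delta>0$ there is an $R$ with the following property. Each member $V$ of the family carries finitely supported probability measures $\xi_v$, for $v\in V$, such that
\begin{equation}\label{eq:A}
\supp\xi_v\subset B(v,R),\qquad \|\xi_v-\xi_{v'}\|\leq\delta\ \textrm{ whenever }\ d(v,v')\leq r.
\end{equation}
For a single space we say that $V$ has property A. For spaces of bounded geometry this agrees with Yu's definition \cite{hr}. By pushing measures forward, one sees that the property is preserved by quasi-isometries with uniform constants.

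\begin{lem}\label{lem:index}
Let $\La'$ have finite index in a finitely generated group $\La$. The inclusions $N\bs\La'\to N\bs\La$, for $N\leq\La'$, are quasi-isometries with constants independent of $N$.
\end{lem}
\begin{proof}
The inclusions are uniformly Lipschitz. Write $\La=\bigsqcup_{t\in T}\La't$ with $1\in T$. The retraction $N\lambda't\mapsto N\lambda'$ moves points a bounded distance. It is uniformly Lipschitz, because there are only finitely many elements $tst'^{-1}$ with $t,t'\in T$ and $s$ a generator of $\La$.
\end{proof}

\begin{lem}\label{lem:amenable}
Let $Q$ be a finitely generated exact group. The graphs $A\bs Q$, with $A\leq Q$ amenable, have property A uniformly.
\end{lem}
\begin{proof}
Take measures $\xi_q$ on $Q$ as in \eqref{eq:A}. Write $\xi_q=q\eta_q$, where $\eta_q$ is supported in the finite ball $B(1,R)$. Then $\|\eta_q-s\eta_{qs}\|\leq\delta$ for $|s|\leq r$. Let $\bar\eta_q$ be the average of $a\mapsto\eta_{aq}$ for a right invariant mean on $A$. It depends only on $Aq$, and by convexity it satisfies the same inequality. The images of the measures $\bar\eta_q$ under $b\mapsto Aqb$ satisfy \eqref{eq:A} on $A\bs Q$, with the same $R$.
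\end{proof}

Let $\G_0$ be a group with a finite symmetric generating set $S$. For a finite measure $\theta$ on a right $\G_0$--space, put
\[\partial\theta=\sum_{s\in S}\|\theta s-\theta\|.\]
Equivariant maps do not increase $\partial$. If $\theta$ has density $f$ with respect to an invariant measure, then the inequality $|\sqrt a-\sqrt b|^2\leq|a-b|$ gives
\begin{equation}\label{eq:sqrt}
\sum_{s\in S}\|(\sqrt f)s-\sqrt f\|_2^2\leq\partial\theta.
\end{equation}

Property A will be applied as follows. Let $\mu$ be an invariant probability measure on a countable $\G_0$--set $Y$, and let $\zeta_y$, for $y\in Y$, be finitely supported probability measures on a set $V$. For $w\in V$, define the \emph{piece} $\theta^w$ of $\mu$ by $\theta^w(y)=\mu(y)\zeta_y(w)$. Interchanging sums gives
\begin{equation}\label{eq:cut}
\sum_w\|\theta^w\|=1,\qquad \sum_w\partial\theta^w=\sum_{s\in S}\sum_{y\in Y}\mu(y)\,\|\zeta_{ys}-\zeta_y\|.
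\end{equation}

\subsection{Commensurations and rational matrices}

The following facts are standard.

\begin{lem}\label{lem:model}
Let $\La<G$ be an arithmetic lattice. There are a subgroup $G_\Q<G$ and an embedding $G_\Q\to\SL_d(\Q)$ such that:
\begin{enumerate}
\item $G_\Q\cap\SL_d(\Z)$ contains $\La$ with finite index;
\item if $\G<\La$ is Zariski dense in $G$, then $\Comm(\G)<G_\Q$, and the Zariski closure of $\G$ in $\SL_d$ is connected and $\Q$--simple.
\end{enumerate}
\end{lem}
\begin{proof}
Since $\La$ is arithmetic, there are a number field $k$, an adjoint absolutely simple $k$--group $\bH$, and an archimedean place $v$, such that $G=\bH(k_v)^\circ$, the group $\bH$ is compact at the other archimedean places, and $\La$ is commensurable with $\bH(\mathcal O_k)$ (see \cite{margulis}). Put $G_\Q=G\cap\bH(k)$.

Let $g\in\Comm(\G)$. Then $g$ conjugates a Zariski dense subgroup of $\bH(k)$ into $\bH(k)$. For $\tau\in\mathrm{Aut}(\C/k)$, the element $g^{-1}\tau(g)$ centralizes that subgroup, and so is trivial. Hence $g\in G_\Q$. The case $\G=\La$ gives $\La<G_\Q$.

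Let $G_\Q$ act by the adjoint representation on the $k$--Lie algebra of $\bH$, viewed as a $\Q$--vector space. A finite index subgroup of $\La$ preserves a $\Z$--lattice, and the sum of the finitely many $\La$--translates of this lattice is preserved by $\La$. A basis of the sum gives (1).

The Zariski closure of $\G$ lies in the connected $\Q$--simple group $\mathbf R=\mathrm{Res}_{k/\Q}\bH$, whose real Lie algebra is $\mathfrak g\oplus\mathfrak u$ with $\mathfrak u$ compact. The Lie algebra $\mathfrak l$ of the closure surjects onto $\mathfrak g$, so a Levi factor contains a copy of $\mathfrak g$. This copy maps trivially to $\mathfrak u$, whence $\mathfrak g\subset\mathfrak l$. The largest ideal of $\mathfrak g\oplus\mathfrak u$ contained in $\mathfrak l$ is thus nonzero, and it is defined over $\Q$. So the closure is $\mathbf R$.
\end{proof}

\section{Finite orbits and almost invariant measures}

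In this section and the next, $\La<G$ is an arithmetic lattice and $\G<\La$ is Zariski dense. By Lemmas~\ref{lem:index} and~\ref{lem:model}, in proving Theorems~\ref{thm:quotient} and~\ref{thm:coset} we may enlarge $\La$ and assume that
\[\La=G_\Q\cap\SL_d(\Z).\]
By \cite{tits}, $\G$ contains a finitely generated, Zariski dense, non-amenable subgroup $\G_0$. Fix a finite symmetric generating set $S$ of $\G_0$. Normalize Haar measure on $G$ so that it induces a probability measure $m$ on $\La\bs G$. For $N\leq\La$, we write $\pi\colon N\bs G\to\La\bs G$ for the projection.

\subsection{Equidistribution and expansion}\label{sec:orbits}

We shall use the following two theorems.

\begin{theorem}[Benoist--Quint {\cite[\S1]{bq}}; see also \cite{bq3}]\label{thm:bq}
The uniform probability measures on any sequence of distinct finite $\G_0$--orbits in $\La\bs G$ converge weakly to $m$.
\end{theorem}

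\begin{theorem}[He--de Saxc\'e {\cite[Th\'eor\`eme 2]{hs}}]\label{thm:hs}
If a finite symmetric set $S\subset\SL_d(\Z)$ generates a group with $\Q$--simple Zariski closure, then the Cayley graphs of the reductions of this group modulo $q$, for all $q\geq1$, form a family of expanders.
\end{theorem}

When the Zariski closure is $\SL_d$, Theorem~\ref{thm:hs} is due to Bourgain and Varj\'u \cite{bv}.

\begin{lem}\label{lem:expand}
There is a $\kappa>0$ with the following property. For every $g\in G_\Q$, the $\G_0$--orbit $O$ of $\La g$ is finite. If $\nu$ is its uniform probability measure, then every probability measure $\theta$ on $O$ satisfies
\[\|\theta-\nu\|^2\leq\kappa\,\partial\theta.\]
\end{lem}
\begin{proof}
Let $a$ be a common denominator for the entries of $g$ and $g^{-1}$. If $\gamma\in\G_0$ is congruent to $1$ modulo $a^2$ then $g\gamma g^{-1}\in\La$. So $O$ is a quotient of the reduction of $\G_0$ modulo $a^2$. By Lemma~\ref{lem:model} and Theorem~\ref{thm:hs}, there is a $c>0$, independent of $g$, such that
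\[\sum_{s\in S}\|us-u\|_2^2\geq c\,(1-\langle u,e\rangle^2)\]
for all real unit vectors $u\in\ell^2(O)$, where $e=\sqrt\nu$. Take $u=\sqrt\theta$. The Cauchy--Schwarz inequality and \eqref{eq:sqrt} give
\[\|\theta-\nu\|^2\leq\|u-e\|_2^2\,\|u+e\|_2^2=4(1-\langle u,e\rangle^2)\leq\frac4c\,\partial\theta.\qedhere\]
\end{proof}

\subsection{Localizing a lifted orbit}\label{sec:local}

Suppose from now on that $g_n\in G_\Q$ is a sequence for which the $\G_0$--orbits $O_n$ of the points $\La g_n$ are distinct. Let $\nu_n$ be the uniform probability measure on $O_n$, and put
\[L_n=\La\cap g_n\G_0g_n^{-1}.\]
For $N\leq\La$, a comparison of stabilizers shows that the $\G_0$--orbit of $Ng_n\in N\bs G$ has cardinality
\begin{equation}\label{eq:degree}
[L_n:L_n\cap N]\cdot|O_n|.
\end{equation}
Call a sequence of subgroups $N_n\leq\La$ \emph{admissible} if each index $[L_n:L_n\cap N_n]$ is finite and the graphs $N_n\bs\La$ have property A uniformly. We then write $Y_n\subset N_n\bs G$ for the finite $\G_0$--orbit of $N_ng_n$. No bound on the indices is assumed, and the $Y_n$ need not be expanders.

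\begin{lem}\label{lem:local}
Let $(N_n)$ be admissible and let $\ep>0$. There is a compact set $E\subset G$ such that, for all large $n$, there are an element $\lambda_n\in\La$ and a probability measure $\theta_n$ on $Y_n$ with
\[\partial\theta_n\leq\ep,\qquad\|\pi_*\theta_n-\nu_n\|\leq\ep,\qquad\theta_n(N_n\lambda_nE)\geq1-\ep.\]
\end{lem}
\begin{proof}
Let $\delta>0$. By Theorem~\ref{thm:bq}, there is a compact set $E_0\subset G$ with $\nu_n(\La E_0)\geq1-\delta$ for all large $n$. Call $y\in Y_n$ \emph{good} if $\pi(y)\in\La E_0$. For good $y$, choose a vertex $q(y)=N_n\lambda$ of $N_n\bs\La$ with $y\in N_n\lambda E_0$. For the other points, choose $q(y)$ arbitrarily.

Suppose that $y$ and $ys$ are both good, where $s\in S$. Write $y=N_n\lambda e$ and $ys=N_n\lambda'e'$, with $q(y)=N_n\lambda$, $q(ys)=N_n\lambda'$ and $e,e'\in E_0$. Then $q(ys)=q(y)\,ese'^{-1}$, and $ese'^{-1}$ lies in the finite set $\La\cap E_0SE_0^{-1}$. So $d(q(y),q(ys))\leq r$, for an $r$ independent of $n$.

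Take $R$ and measures $\xi_v$ on $N_n\bs\La$ as in \eqref{eq:A}. Apply \eqref{eq:cut} to the uniform measure $\mu$ on $Y_n$, with $\zeta_y=\xi_{q(y)}$. Since $\pi_*\mu=\nu_n$, for each $s$ the points $y$ and $ys$ are both good outside a set of measure at most $2\delta$. Hence
\[\sum_w\partial\theta^w\leq5|S|\delta=5|S|\delta\sum_w\|\theta^w\|.\]
So there is a vertex $w=N_n\lambda_n$ for which $\theta^w\neq0$ and $\theta_n=\theta^w/\|\theta^w\|$ satisfies $\partial\theta_n\leq5|S|\delta$. By Lemma~\ref{lem:expand},
\[\|\pi_*\theta_n-\nu_n\|\leq\delta',\qquad\textrm{where }\delta'=(5\kappa|S|\delta)^{1/2}.\]
In particular, the good points have $\theta_n$--measure at least $1-\delta-\delta'$. A good point $y$ in the support of $\theta_n$ has $d(q(y),w)\leq R$. It therefore lies in $N_n\lambda_nE$, where $E=B_\La(1,R)E_0$ and $B_\La(1,R)$ is the word ball in $\La$. Taking $\delta$ small proves the lemma.
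\end{proof}

\section{Limits of coset spaces and completing the proof}\label{sec:limits}

We keep the notation of Section~\ref{sec:local}. Theorems~\ref{thm:quotient} and~\ref{thm:coset} are consequences of the next two statements.

\begin{prop}\label{prop:finite}
Let $(N_n)$ be admissible, and let $N_n\leq M_n\leq\La$. If the indices $[L_n:L_n\cap M_n]$ are bounded, then $M_n$ has finite index in $\La$ for all large $n$.
\end{prop}

\begin{prop}\label{prop:coamenable}
If a constant sequence $N_n=N$ is admissible, then $N$ is co-amenable in $G$.
\end{prop}

\begin{proof}[Proof of Theorems~\ref{thm:quotient} and~\ref{thm:coset}, assuming the propositions]
Put $C=\Comm(\G)$, and suppose that $[C:C\cap\La]=\infty$. Then $C$ has infinite image in $\La\bs G$. By Lemmas~\ref{lem:model} and~\ref{lem:expand}, each point of this image has finite $\G_0$--orbit. So we can choose $g_n\in C$ for which the orbits $O_n$ are distinct. Since $L_n\leq g_n\G g_n^{-1}$, we have
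\begin{equation}\label{eq:Ln}
[L_n:L_n\cap\G]<\infty,\qquad L_n\leq C\cap\La.
\end{equation}

In the situation of Theorem~\ref{thm:coset}, the constant sequence $N$ is admissible by \eqref{eq:Ln}, and Proposition~\ref{prop:coamenable} gives (1). If $N=\G$, then Proposition~\ref{prop:finite} with $M_n=C\cap\La$ gives (2).

In the situation of Theorem~\ref{thm:quotient}, put $A_n=\phi(L_n\cap\La')$. By \eqref{eq:Ln}, a finite index subgroup of $A_n$ lies in $\phi(\G\cap\La')$. So $A_n$ is amenable and has infinite index in $Q$. Put $N_n=M_n=\phi^{-1}(A_n)$. This group contains $L_n\cap\La'$, so
\[[L_n:L_n\cap M_n]\leq[\La:\La'].\]
As $N_n\bs\La'=A_n\bs Q$, Lemmas~\ref{lem:index} and~\ref{lem:amenable} show that $(N_n)$ is admissible. But each $M_n$ has infinite index in $\La$, contradicting Proposition~\ref{prop:finite}.
\end{proof}

To prove the propositions we need two facts about a unitary representation of $G$.
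\begin{itemize}
\item[(HM)] A vector fixed by an unbounded subgroup is fixed by $G$. This is a consequence of the Howe--Moore theorem \cite{hm}.
\item[(ST)] If a non-amenable discrete subgroup has almost invariant vectors, then so does $G$. This is the spectral transfer principle \cite{nevo,shalom}: if $G$ has no almost invariant vectors, then some tensor power of the representation is weakly contained in the regular representation.
\end{itemize}

\subsection{Invariant vectors}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
Let $D$ bound the indices. If the proposition fails, we may pass to a subsequence along which every $M_n$ has infinite index. Apply Lemma~\ref{lem:local} with $\ep=1/4$, and put
\[M_n'=\lambda_n^{-1}M_n\lambda_n,\qquad P_n=\lambda_n^{-1}M_ng_n\G_0\subset G.\]
The set $P_n$ is invariant under $M_n'$ on the left and $\G_0$ on the right. By \eqref{eq:degree}, it is a union of at most $D|O_n|$ cosets of $M_n'$. Let $\omega_n$ be the counting measure on $P_n$, divided by $|O_n|$.

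The set $Y_n\cap N_n\lambda_nE$ has $\theta_n$--measure at least $3/4$, so its image in $O_n$ has $\nu_n$--measure at least $1/2$. Each point of this image has the form $\La e$ with $e\in P_n\cap E$. Therefore
\[\omega_n(E)\geq1/2.\]
On the other hand, $\omega_n$ is at most the counting measure on $\La g_n\G_0\subset G$ divided by $|O_n|$. By Theorem~\ref{thm:bq}, the latter measures converge vaguely to Haar measure. So along a subsequence, $\omega_n$ converges vaguely to $f\,dg$, where $0\leq f\leq1$ and $\int_Ef\geq1/2$.

Passing to a further subsequence, there is a subgroup $M\leq\La$ such that on each finite subset of $\La$, the groups $M_n'$ eventually agree with $M$. Then $f$ is invariant under $M$ on the left and $\G_0$ on the right.

We claim that $\int_{M\bs G}f\leq D$. Let $F\in C_c(G)$ be non-negative, with $\sum_{\lambda\in M}F(\lambda g)\leq1$ for all $g$. For $g\in\supp F$, only elements of the finite set $\La\cap(\supp F)(\supp F)^{-1}$ can contribute to such a sum. So for large $n$ we have $\sum_{\lambda\in M_n'}F(\lambda g)\leq1$ for $g\in\supp F$, and hence for all $g$. Summing over the cosets in $P_n$ gives $\omega_n(F)\leq D$, and so $\int_GFf\leq D$. Every compactly supported continuous function $M\bs G\to[0,1]$ has the form $\sum_{\lambda\in M}F(\lambda\,\cdot)$ for such an $F$. This proves the claim.

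Thus $f$ is a nonzero $\G_0$--fixed vector in $L^2(M\bs G)$. By (HM) it is constant, so $M$ has finite covolume and hence finite index in $\La$. In particular $M$ is finitely generated, so $M\leq M_n'$ for large $n$. This contradicts the assumption that $M_n$ has infinite index.
\end{proof}

\subsection{Almost invariant vectors}

\begin{proof}[Proof of Proposition~\ref{prop:coamenable}]
Apply Lemma~\ref{lem:local} with a small $\ep>0$, and put $N_n'=\lambda_n^{-1}N\lambda_n$. The map $N\lambda_ng\mapsto N_n'g$ identifies $N\bs G$ with $N_n'\bs G$ and commutes with $\pi$ and with the action of $G$. Under this identification, let $\theta_n'$ be the restriction of $\theta_n$ to $N_n'E$. Then
\[\|\theta_n'\|\geq1-\ep,\qquad\partial\theta_n'\leq(2|S|+1)\ep.\]

Put $E_1=E\cup ES$. There are only finitely many possibilities for the set $N_n'\cap E_1E_1^{-1}$. Pass to a subsequence along which it is constant, and let $N'$ be the first group $N_n'$ of this subsequence. Then $N_n'g\mapsto N'g$, for $g\in E_1$, is a well defined bijection between the two images of $E_1$. It commutes with $\pi$, and on the image of $E$ it commutes with each $s\in S$. It therefore carries $\theta_n'$ to a measure $\eta_n$ on the fixed compact set $N'E\subset N'\bs G$, with
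\[\|\eta_n\|\geq1-\ep,\qquad\partial\eta_n\leq(2|S|+1)\ep,\qquad\pi_*\eta_n\leq\pi_*\theta_n.\]

Let $\eta$ be a weak limit point of the $\eta_n$. It satisfies the first two of these inequalities, since the supports lie in a fixed compact set and total variation is lower semicontinuous. By Lemma~\ref{lem:local} and Theorem~\ref{thm:bq},
\[\pi_*\eta(\psi)\leq m(\psi)+\ep\]
for all compactly supported continuous $\psi\colon\La\bs G\to[0,1]$. By regularity, $\pi_*\eta$ gives mass at most $\ep$ to every $m$--null set. The covering map $\pi$ takes Haar null sets to null sets, so the singular part of $\eta$ has mass at most $\ep$.

Let $\eta_{ac}$ be the absolutely continuous part of $\eta$, with density $f$. The Lebesgue decomposition is $G$--equivariant, so $\partial\eta_{ac}\leq\partial\eta$. By \eqref{eq:sqrt}, the vector $u=\sqrt f$ in $L^2(N'\bs G)\cong L^2(N\bs G)$ satisfies
\[\|u\|_2^2\geq1-2\ep,\qquad\sum_{s\in S}\|us-u\|_2^2\leq(2|S|+1)\ep.\]
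As $\ep$ was arbitrary, $\G_0$ has almost invariant vectors in $L^2(N\bs G)$. By (ST), so does $G$.
\end{proof}

This completes the proof of Theorems~\ref{thm:quotient} and~\ref{thm:coset}.

\subsection{An example}\label{sec:example}

Property A cannot be dropped from Theorem~\ref{thm:coset}. Let $\G_0<\PSL_2(\Z)$ be a Schottky group of rank two. Choose two rational points in the interior of a fundamental domain for its action on the domain of discontinuity in the circle. Let $t\in\PSL_2(\Q)$ fix these points and have eigenvalues $2^{\pm j}$. For large $j$, the group $\Delta=\langle\G_0,t\rangle$ is again Schottky.

The group $\G=\Delta\cap\PSL_2(\Z)$ is non-elementary and is commensurated by $\Delta$. No nontrivial power of $t$ is integral, so $\Comm(\G)\cap\PSL_2(\Z)$ has infinite index in $\Comm(\G)$. However, $\Comm(\G)$ preserves the limit set of $\G$, which is a Cantor set, and so it contains no lattice. Thus conclusion (2) of Theorem~\ref{thm:coset} fails, and it follows that $\G\bs\PSL_2(\Z)$ does not have property A.

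\section{Hecke averages for general discrete groups}\label{sec:general}

In this section we prove Theorem~\ref{thm:general}. No ambient lattice is assumed. The finite orbits used above are replaced by the following measures.

\begin{lem}\label{lem:escape}
Let $\G<G$ be discrete, of infinite covolume, and with dense commensurator. Suppose that every $W_B$ has finite volume. Then there are countably supported, right $\G$--invariant probability measures $\mu_n$ on $\G\bs G$ such that $\mu_n(W_B)\to0$ for every compact $B$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:general}, assuming Lemma~\ref{lem:escape}]
By Margulis' criterion, it suffices to show that $\G$ is a lattice. Suppose that it is not, and take $\mu_n$ as in the lemma.

Let $\G_0<\G$ be a non-amenable subgroup with a finite symmetric generating set $S$. If $Y$ is a $\G_0$--set with amenable stabilizers, then $\ell^2(Y)$ is weakly contained in the regular representation. By \eqref{eq:sqrt}, there is therefore a $c>0$ such that
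\begin{equation}\label{eq:kesten}
\partial\theta\geq c\,\|\theta\|
\end{equation}
for every such $Y$ and every non-negative $\theta\in\ell^1(Y)$.

Write $B_a$ for the closed ball of radius $a$ about $1\in G$, and choose $r$ with $S\subset B_r$. Fix $\delta<c/|S|$, and take $R$ and measures $\xi_y$ on $\G\bs G$ as in \eqref{eq:A}. Cut $\mu_n$ into pieces $\theta^w$ using $\zeta_y=\xi_y$. The piece $\theta^w$ is supported in $wB_R$, and \eqref{eq:cut} gives $\sum_w\partial\theta^w\leq|S|\delta$.

Put $B=B_{2R+3r}$, and suppose that $w\notin W_B$. Then the group $A=\langle\Stab_G(w)\cap B\rangle$ is amenable. For each $y\in wB_{R+r}$ choose $b_y\in B_{R+r}$ with $y=wb_y$. The map $y\mapsto Ab_y\in A\bs G$ is injective. If $y\in wB_R$ and $s\in S$, then $b_ysb_{ys}^{-1}\in\Stab_G(w)\cap B$, so $Ab_ys=Ab_{ys}$. Hence $\theta^w$ lifts to a measure on $A\bs G$ with the same mass and the same value of $\partial$. The stabilizers of $\G_0$ on $A\bs G$ are amenable, so $\theta^w$ satisfies \eqref{eq:kesten}.

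If instead $w\in W_B$, then $\theta^w$ is supported in $W_{B'}$, where $B'=B_RBB_R$. The total mass of these pieces is at most $\mu_n(W_{B'})$. Altogether,
\[|S|\delta\geq c\,\bigl(1-\mu_n(W_{B'})\bigr).\]
Letting $n\to\infty$ contradicts the choice of $\delta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:escape}]
Choose $h_1,h_2,\ldots\in\Comm(\G)$ forming a dense subset of $G$. The set $D_i=\G h_i\G\cup\G h_i^{-1}\G$ is a union of a finite number $d_i$ of cosets $\G h$. Define a Markov operator on $\G\bs G$ by
\[P\psi(\G x)=\sum_{i\geq1}\frac{2^{-i}}{d_i}\sum_{\G h\subset D_i}\psi(\G hx).\]
It commutes with right translations. For $h\in\Comm(\G)$ and $F\geq0$, we have
\[\int_{\G\bs G}\ \sum_{\G h'\subset\G h\G}F(\G h'x,\G x)\,dx=\int_{(\G\cap h^{-1}\G h)\bs G}F(\G hx,\G x)\,dx.\]
The substitution $x\mapsto h^{-1}x$ replaces $h$ by $h^{-1}$ and exchanges the arguments of $F$. So $P$ is a self-adjoint contraction of $L^2(\G\bs G)$, and
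\[2\langle\psi-P\psi,\psi\rangle=\sum_{i\geq1}\frac{2^{-i}}{d_i}\int_{\G\bs G}\ \sum_{\G h\subset D_i}|\psi(\G hx)-\psi(\G x)|^2\,dx.\]
A vector fixed by $P$ thus lifts to a function on $G$ invariant under left translation by every $h_i$. Such a function is constant, and so the vector is zero, as the volume is infinite. By the mean ergodic theorem, the operators $T_n=\frac1n\sum_{j<n}P^j$ tend strongly to $0$.

Define $\mu_n(\psi)=T_n\psi(y_0)$, where $y_0\in\G\bs G$ is the identity coset. This is a countably supported probability measure. It is right $\G$--invariant because $\G$ fixes $y_0$.

Given $B$, let $\chi\geq0$ be a continuous function of integral one supported in a compact symmetric neighborhood $U$ of $1\in G$, and put
\[\psi(y)=\int_G\mathbf 1_{W_{UBU}}(yu)\,\chi(u)\,du.\]
Then $\psi$ is non-negative, lies in $L^2(\G\bs G)$, and equals $1$ on $W_B$. Moreover,
\[\sup_y|\psi(yg)-\psi(y)|\leq\|\chi(g^{-1}\,\cdot)-\chi\|_1\qquad(g\in G).\]
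The same bound holds for each $T_n\psi$, so these functions are equicontinuous. They tend to $0$ in $L^2$, and hence pointwise. Therefore $\mu_n(W_B)\leq T_n\psi(y_0)\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bq}
Y.~Benoist and J.-F.~Quint,
Mesures stationnaires et ferm\'es invariants des espaces homog\`enes.
\emph{Ann. of Math.} 174 (2011), 1111--1162.

\bibitem{bq3}
Y.~Benoist and J.-F.~Quint,
Stationary measures and invariant subsets of homogeneous spaces (III).
\emph{Ann. of Math.} 178 (2013), 1017--1059.

\bibitem{bv}
J.~Bourgain and P.~Varj\'u,
Expansion in $\SL_d(\Z/q\Z)$, $q$ arbitrary.
\emph{Invent. Math.} 188 (2012), 151--173.

\bibitem{bfmvl}
N.~Brody, D.~Fisher, M.~Mj and W.~van Limbeek,
Greenberg--Shalom's commensurator hypothesis and applications.
arXiv:2308.07785.

\bibitem{bnsww}
J.~Brodzki, G.~Niblo, J.~\v Spakula, R.~Willett and N.~Wright,
Uniform local amenability.
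\emph{J. Noncommut. Geom.} 7 (2013), 583--603.

\bibitem{fmvl}
D.~Fisher, M.~Mj and W.~van Limbeek,
Commensurators of normal subgroups of lattices.
arXiv:2202.04027.

\bibitem{greenberg}
L.~Greenberg,
Commensurable groups of Moebius transformations.
\emph{Ann. of Math. Studies} 79 (1974), 227--237.

\bibitem{gromov}
M.~Gromov,
Random walk in random groups.
\emph{Geom. Funct. Anal.} 13 (2003), 73--146.

\bibitem{ghw}
E.~Guentner, N.~Higson and S.~Weinberger,
The Novikov conjecture for linear groups.
\emph{Publ. Math. IH\'ES} 101 (2005), 243--268.

\bibitem{hs}
W.~He and N.~de Saxc\'e,
Trou spectral dans les groupes simples.
arXiv:2103.06679.

\bibitem{hr}
N.~Higson and J.~Roe,
Amenable group actions and the Novikov conjecture.
\emph{J. Reine Angew. Math.} 519 (2000), 143--153.

\bibitem{hm}
R.~Howe and C.~Moore,
Asymptotic properties of unitary representations.
\emph{J. Funct. Anal.} 32 (1979), 72--96.

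\bibitem{km1}
T.~Koberda and M.~Mj,
Commutators, commensurators, and $\PSL_2(\Z)$.
arXiv:1810.11429.

\bibitem{km2}
T.~Koberda and M.~Mj,
Commensurators of thin normal subgroups and abelian quotients.
arXiv:1907.04129.

\bibitem{llr}
C.~Leininger, D.~Long and A.~Reid,
Commensurators of finitely generated nonfree Kleinian groups.
\emph{Algebr. Geom. Topol.} 11 (2011), 605--624.

\bibitem{margulis}
G.~A.~Margulis,
\emph{Discrete subgroups of semisimple Lie groups}.
Springer, 1991.

\bibitem{mj}
M.~Mj,
On discreteness of commensurators.
\emph{Geom. Topol.} 15 (2011), 331--350.

\bibitem{nevo}
A.~Nevo,
Spectral transfer and pointwise ergodic theorems for semi-simple Kazhdan groups.
\emph{Math. Res. Lett.} 5 (1998), 305--325.

\bibitem{ny}
P.~Nowak and G.~Yu,
\emph{Large scale geometry}.
European Mathematical Society, 2012.

\bibitem{shalom}
Y.~Shalom,
Explicit Kazhdan constants for representations of semisimple and arithmetic groups.
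\emph{Ann. Inst. Fourier} 50 (2000), 833--863.

\bibitem{tits}
J.~Tits,
Free subgroups in linear groups.
\emph{J. Algebra} 20 (1972), 250--270.

\bibitem{willett}
R.~Willett,
Property A and graphs with large girth.
\emph{J. Topol. Anal.} 3 (2011), 377--384.

\bibitem{yu}
G.~Yu,
The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space.
\emph{Invent. Math.} 139 (2000), 201--240.

\end{thebibliography}
\end{document}
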